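\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,geometry,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\scp}[2]{\langle #1,#2\rangle}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\e}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\amin}{a_{\min}}
\newcommand{\amax}{a_{\max}}
\newcommand{\Dc}{\mathcal D_{\mathrm c}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{Resolvent Bounds and Accumulation of Eigenvalues near the Thresholds of $N$-Body Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
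We prove a quantitative limiting absorption principle for $N$-body Schr\"odinger operators with potentials bounded by $M\ang{x}^{-2}$. All thresholds and eigenvalues, embedded or not, are covered by $C|\log\varepsilon|^{N-1}$ intervals of length $\varepsilon$. At bounded energies outside these intervals, the weighted resolvent is at most $C\varepsilon^{-3/2}$ up to the real axis. The result holds in every dimension, needs no assumption on the subsystems, and its constants depend on the potentials only through $M$. The power of the logarithm and the decay rate are optimal. For particles in $\mathbb R^3$ with potentials of order $o(|x|^{-2})$, we also prove that eigenvalues can accumulate only at the energy of a channel with at least three clusters, and only if a proper subsystem has a two-cluster resonance at that energy.
\end{abstract}

\section{Introduction}

Mourre's method \cite{mourre} describes the resolvent of a self-adjoint operator at the energies where a strict positive commutator estimate holds. On this set, the existence and regularity of the boundary values are understood under optimal assumptions; see \cite{abg} and the recent paper of Kruse \cite{kruse}, which is our starting point. The abstract theory does not say how large the remaining set of energies is, or how fast the resolvent grows near it. We study these two questions for $N$-body Schr\"odinger operators, the class for which the method was invented.

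For these operators, the remaining set consists of the thresholds and eigenvalues. It is closed and countable \cite{pss,fh}. The proof is an induction over subsystems by compactness arguments, and gives no quantitative information. The set can be complicated even for compactly supported potentials. Three particles in $\mathbb R^3$ may have infinitely many bound states, by the Efimov effect \cite{efimov,yafaev74,sobolev}. Each of them gives a threshold of every larger system. Eigenvalues near these thresholds are in general embedded in the continuum, where variational methods do not apply.

Our first result (Theorem~\ref{thm:LAP}) shows that, at resolution $\varepsilon$, the exceptional set has only polylogarithmically many points, and that the resolvent is polynomially bounded away from them. Our second result (Theorem~\ref{thm:Efimov}) shows that, in three dimensions, eigenvalues accumulate only in the situation identified by Efimov. Both results hold for every $N$ and at all thresholds.

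The proofs use commutators with the convex functions of Graf and Yafaev \cite{graf,yafaev93}; see \cite{aiis} for their use in stationary problems. Such a commutator does not see the potentials inside the clusters, and all its errors are of the scale-invariant size $|x|^{-2}$. Hence, an approximate eigenfunction has inter-cluster momenta of order $1/R$ at distance $R$. Each dyadic scale then contributes only boundedly many states for each state of a subsystem, which gives the first theorem. For the second theorem, we pass to a scaling limit, in the spirit of the contradiction arguments for resolvent estimates \cite{burq}. We show that the limit is a stationary density matrix for the free motion of the clusters. This step rests on the classical fact that subspaces of codimension at least four carry no point interactions \cite{svendsen}. Only codimension three requires information on the subsystems.

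Several related results are known. Perry \cite{perry} showed that eigenvalues do not accumulate at thresholds from above. The discrete spectrum is finite if the lowest threshold is a two-cluster threshold \cite{vz,sigal}. Following Amado and Greenwood \cite{ag}, it was also shown to be finite for $N\geq4$ if the essential spectrum is $[0,\infty)$ and only the $(N-1)$-particle subsystems have virtual levels \cite{gridnev,bbv}. Skibsted and Wang \cite{sw} analyse two-cluster thresholds in detail, including embedded ones and Coulomb forces, but exclude thresholds with three or more clusters. Accumulation at three-cluster thresholds is predicted in the physics literature \cite{bh}. Effective limiting absorption principles for one particle were proved in \cite{rt}. We are not aware of earlier results of the present kind at arbitrary thresholds.

\subsection{Notation}

Let $X\neq\{0\}$ be a Euclidean space, and let $\{X_a\}$ be a finite family of subspaces which is closed under intersections and contains $X_{\amin}=X$ and $X_{\amax}=\{0\}$. We write $a\leq b$ if $X_a\supset X_b$, and denote by $n$ the largest length of a chain $a_0<\dots<a_n$. We set $X^a=X_a^\perp$ and decompose $x=x_a+x^a$. The gradient and the Laplacian on $X_a$ are $\nabla_a$ and $\Delta_a$. The sets $X_a'=X_a\setminus\bigcup_{b>a}X_b$ form a partition of $X$.

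Throughout, $\ang{x}=(1+|x|^2)^{1/2}$, and
\begin{align}\label{eq:H}
H=-\Delta+\sum_{a\neq\amin}V_a(x^a),\qquad |V_a(x^a)|\leq M\ang{x^a}^{-2},
\end{align}
where the $V_a$ are real and measurable. The subsystems are the operators $H^a=-\Delta_{X^a}+\sum_{\amin\neq b\leq a}V_b$ on $L^2(X^a)$, with $H^{\amin}=0$ on $\mathbb C$. A subsystem is proper if $a\neq\amax$, and the eigenvalues of the proper subsystems are the thresholds. We set $H_a=H^a-\Delta_a$ and $I_a=H-H_a$. For $N$ particles in $\mathbb R^d$ with the centre of mass removed, $a$ runs over the cluster decompositions, $n=N-1$, and $\dim X_a=d(k-1)$ if $a$ has $k$ clusters.

We write $\|u\|_s=\|\ang{x}^su\|$, where $\|\cdot\|$ is the $L^2$-norm. The closed ball of radius $\rho$ about the origin is $B_\rho$. The space of compactly supported functions in the Sobolev space $W^{2,2}$ is denoted by $\Dc$. A function on $[0,\infty)$ acts on $X$ as a function of $|x|$.

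\subsection{Threshold Resonances}

For $\tau\in\mathbb R$, let $\mathcal N_\tau$ be the space of functions $\phi$ for which there exist $u_k\in\Dc$ such that
\begin{align}\label{eq:N}
\|u_k-\phi\|_{-1}\to0,\qquad\|(H-\tau)u_k\|_1\to0.
\end{align}
Its elements solve $H\phi=\tau\phi$, and it contains the eigenfunctions with eigenvalue $\tau$. The second condition serves to exclude scattering solutions. We say that $H$ has a \emph{resonance} at $\tau$ if $\mathcal N_\tau\not\subset L^2$. For two particles in $\mathbb R^3$ with a compactly supported potential, a resonance at zero is a solution which behaves like $|x|^{-1}$ at infinity, as usual.

\subsection{Main Results}

\begin{thm}\label{thm:LAP}
Let $s\in(1/2,1)$. There exists a constant $C$, depending only on $s$, $M$, and the family $\{X_a\}$, with the following property. For every $\varepsilon\in(0,1/4]$, there exists a union $\mathcal E_\varepsilon$ of at most $C|\log\varepsilon|^n$ intervals of length $\varepsilon$ such that:
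\begin{enumerate}[label=(\alph*)]
\item All eigenvalues and thresholds of $H$ belong to $\mathcal E_\varepsilon$.
\item For all $z\in\mathbb C\setminus\mathbb R$ with $\Re z\notin\mathcal E_\varepsilon$,
\begin{align}\label{eq:LAP}
\big\|\ang{\sqrt\varepsilon\,x}^{-s}(H-z)^{-1}\ang{\sqrt\varepsilon\,x}^{-s}\big\|\leq C\ang{z}^{1/2}\varepsilon^{-3/2}.
\end{align}
\item Outside a union of at most $C|\log\varepsilon|^{n-1}$ intervals of length $\varepsilon$, the operator $H$ has at most $C|\log\varepsilon|^n$ eigenvalues, counted with multiplicity.
\end{enumerate}
\end{thm}

In particular, the eigenvalues and thresholds form a set of Minkowski dimension zero. The bound \eqref{eq:LAP} remains true with the weights $\ang{x}^{-s}$, and it passes to the boundary values provided by Mourre theory. We show in Appendix~\ref{appx} that, in the class \eqref{eq:H}, the exponent $n$ cannot be lowered, and that no power of the logarithm suffices for potentials of order $\ang{x}^{-\mu}$ with $\mu<2$. We do not claim that the exponent $3/2$ is optimal.

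The second theorem locates the accumulation points of the eigenvalues for particles in $\mathbb R^3$.

\begin{thm}\label{thm:Efimov}
Assume that every $\dim X_a$ is a multiple of three, and that $|x^a|^2V_a(x^a)\to0$ as $|x^a|\to\infty$. Let $\tau$ be an accumulation point of eigenvalues of $H$. Then, there exist $a<c<\amax$ with $\dim X_a-\dim X_c=3$ such that $\tau$ is an eigenvalue of $H^a$, and $H^c$ has a resonance at $\tau$.
\end{thm}

For particles, $a$ has at least three clusters, and $c$ is obtained by merging two of them. The subsystems may have bound states, eigenvalues at $\tau$, and resonances at other energies, and $H$ itself may have a resonance at $\tau$. None of these produces an accumulation. For example, the eigenvalues of four particles can accumulate only at zero and at the finitely many eigenvalues of the pairs. The theorem gives a necessary condition; it does not assert the converse.

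\section{Commutators with Convex Functions}\label{sec:Commutators}

In this section and the next, constants depend on the potentials only through $M$.

\subsection{Radius Functions}

We call a smooth function $f$ \emph{adapted} if, for every $b$, each point of $X_b$ in its domain has a neighbourhood on which $f(x)=f(x_b)$. A \emph{radius} is a convex function $r$ on $X$ which is positively homogeneous of degree one, is adapted on $X\setminus\{0\}$, and satisfies $|x|\leq r(x)\leq2|x|$. The following construction is due to Yafaev \cite{yafaev93}.

\begin{lem}\label{lem:Radius}
Let $a\neq\amax$ and $y\in X_a'$. There exists a radius which is a constant multiple of $|x_a|$ near $y$.
\end{lem}

\begin{proof}
Let $d_b=\dim X_b$, and let $\delta>0$ be small. For $b\neq\amax$, take independent random variables $\sigma_b$ with smooth densities, compactly supported in $(1+\delta^{d_b},1+2\delta^{d_b})$. Let $r(x)$ be the expectation of $\max_b\sigma_b|x_b|$. Convexity, homogeneity, and the bounds are clear. Near a point $x\neq0$, we may omit the indices with $|x_b|<|x|/2$, and the substitution $t_b=\sigma_b|x_b|$ shows that $r$ is smooth.

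Let $0\neq x\in X_c$, and suppose that the maximum is attained at some $b\not\geq c$. Then, $\sigma_b|x_b|\geq|x|$, and so $|x^b|^2\leq C\delta^{d_b}|x|^2$. The space $X_e=X_b\cap X_c$ has dimension $d_e<d_b$, and $|x^e|\leq C(|x^b|+|x^c|)=C|x^b|$. Thus, for small $\delta$, we have $e\neq\amax$ and
\[
\sigma_e|x_e|\geq(1+\delta^{d_b-1})(1-C\delta^{d_b})|x|>\sigma_b|x|,
\]
which is a contradiction. Hence, only indices $b\geq c$ contribute near $x$, and $r$ is adapted. Finally, $|y_b|<|y|$ for all $b>a$. For small $\delta$, only $b=a$ therefore contributes near $y$.
\end{proof}

We fix one radius $r$ constructed in this way. Note that it is a multiple of $|x_a|$ near $X_a\setminus\{0\}$ whenever $X_a$ is a minimal non-zero member of the family. We set $Z=r\nabla r\cdot\nabla$. Let $\zeta$ be a smooth non-increasing function with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. The cut-off $\chi_\rho=\zeta(r/\rho)$ equals one on $B_{\rho/2}$, is supported in $B_{2\rho}$, and satisfies
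\begin{align}\label{eq:Cutoff}
|[\Delta,\chi_\rho]u|\leq C\rho^{-2}\,1_{\{\rho\leq r\leq2\rho\}}(|u|+|Zu|).
\end{align}

For any radius $\tilde r$, we define
\[
\Gamma_{\tilde r}u=|x|\,\big(\overline{\nabla u}\cdot\Hess(\tilde r^2)\nabla u\big)^{1/2}.
\]
We say that a derivative of $u$ is \emph{controlled} on a set if it is bounded there by a constant times a finite sum of such expressions. By convexity, $|Zu|\leq C\,\Gamma_ru$. By Lemma~\ref{lem:Radius}, $\nabla_au$ is controlled near each point of $X_a'$, for $a\neq\amax$. Consequently, by compactness, $\nabla J\cdot\nabla u$ is controlled for every adapted $J\in C_0^\infty(X\setminus\{0\})$.

\subsection{The Basic Estimate}

Let $w$ be a smooth positive function on $[0,\infty)$ with $t|w'|+t^2|w''|\leq Kw$, and set
\[
\hat w(t)=\frac1{t^3w(t)}\int_0^tt'^2w(t')^2\diff t'.
\]
We always have $w\leq C\hat w$. If $tw'\geq-\frac54w$, then $\hat w\leq2w$.

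\begin{lem}\label{lem:Basic}
For every radius $\tilde r$, there exists a constant $C$, depending on $w$ only through $K$, such that, for all $z\in\mathbb C$ and $u\in\Dc$,
\begin{align}\label{eq:Basic}
\|w\,\Gamma_{\tilde r}u\|^2\leq C\Big(\|\hat wu\|^2+\big\||x|^2\hat w(H-z)u\big\|^2+|\Im z|\,\|u\|\,\big\||x|^3w\hat w\nabla u\big\|\Big).
\end{align}
\end{lem}

\begin{proof}
Let $\Phi=\Phi_0(\tilde r)$, where $\Phi_0'=t^3w\hat w$, so that $\Phi_0''=t^2w^2$. Since $\tilde r$ is convex,
\[
\Hess\Phi\geq C^{-1}|x|^2w^2\Hess(\tilde r^2),\qquad|\nabla^k\Phi|\leq C|x|^{4-k}w\hat w\quad(1\leq k\leq4).
\]
The antisymmetric operator $D=2\nabla\Phi\cdot\nabla+\Delta\Phi$ satisfies $|Du|\leq C|x|^2w\hat w(|u|+\Gamma_{\tilde r}u)$. Integration by parts gives
\begin{align}\label{eq:Virial}
4\int\overline{\nabla u}\cdot\Hess\Phi\,\nabla u=\int(\Delta^2\Phi)|u|^2+2\Re\scp{-\Delta u}{Du}.
\end{align}
We insert $-\Delta u=(H-z)u+zu-\sum_bV_bu$. The term $zu$ contributes at most $4|\Im z|\,\|u\|\,\|\nabla\Phi\cdot\nabla u\|$.

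To treat $V_b$, choose a smooth function $\theta_b$ on $X\setminus\{0\}$, homogeneous of degree zero, which equals one near $X_b\setminus\{0\}$ and is supported in an open cone where $\tilde r(x)=\tilde r(x_b)$. For $b=\amax$, take $\theta_b=0$. We have $\Re(\overline uDu)=\dv(|u|^2\nabla\Phi)$. On the cone, $\nabla\Phi$ takes values in $X_b$, and $V_b$ is constant along $X_b$. Integrating by parts in $x_b$, we obtain
\[
\Re\scp{V_bu}{Du}=\Re\scp{(1-\theta_b)V_bu}{Du}-\int V_b|u|^2\,\nabla\theta_b\cdot\nabla\Phi.
\]
On the support of $1-\theta_b$, we have $|V_b|\leq C|x|^{-2}$. Thus, this expression is bounded by $C\int w\hat w|u|(|u|+\Gamma_{\tilde r}u)$. The claim follows from \eqref{eq:Virial} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{A Dyadic Partition of Unity}

A \emph{tube cut-off} at $X_a'$, for $a\neq\amax$, is a function
\[
J(x)=\theta(x_a)\zeta_a(x^a),\qquad\theta\in C_0^\infty(X_a'),\quad\zeta_a=\zeta(r^a/\kappa),
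\]
where $r^a$ is the fixed radius of the subsystem $H^a$, and $\zeta_{\amin}=1$. The width $\kappa\leq1/2$ is always taken so small that the tube $\supp\theta\times B_{2\kappa}$ meets no $X_b$ with $b\not\leq a$, that $r(x)=r(x_a)$ near it, and that $\nabla_au$ is controlled on it. Tube cut-offs are adapted.

Choose finitely many tube cut-offs $\tilde J_\nu\geq0$, at sets $X_{a_\nu}'$, which are supported in $\{1/2<|x|<3\}$ and have no common zero in $\{1\leq|x|\leq2\}$. The functions $J_\nu=\tilde J_\nu/\sum_{\nu'}\sum_{j\in\mathbb Z}\tilde J_{\nu'}(2^j\,\cdot)$ are adapted. They give a decomposition
\begin{align}\label{eq:Partition}
u=J_*u+\sum_{R=1,2,4,\dots}\ \sum_\nu u_{R\nu},\qquad u_{R\nu}=J_\nu(x/R)\,u,
\end{align}
where $J_*$ is adapted, supported in $B_2$, and equal to one near the origin. Let $\Gamma u$ be a finite sum of expressions $\Gamma_{\tilde r}u$ which controls $Zu$, $\nabla J_*\cdot\nabla u$, all $\nabla J_\nu\cdot\nabla u$, and $\nabla_{a_\nu}u$ on $\supp J_\nu$. We have $|I_{a_\nu}|\leq CR^{-2}$ on $\supp u_{R\nu}$. Hence, by scaling, with $a=a_\nu$ and $S_R=\{R/2\leq|x|\leq3R\}$,
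\begin{align}\label{eq:Pieces}
\begin{split}
&\|u_{R\nu}\|+R\|\nabla_au_{R\nu}\|+R^2\|(H_a-z)u_{R\nu}\|\leq Cd_R,\\
&d_R=\big\|1_{S_R}\big(|u|+\Gamma u+|x|^2|(H-z)u|\big)\big\|.
\end{split}
\end{align}

\section{Quasimodes}\label{sec:Quasimodes}

For $\lambda\in\mathbb R$ and a function $u\in\Dc$ supported in $B_\rho$, we set
\[
Q_\rho(u,\lambda)=\|u\|+\rho^2\|(H-\lambda)u\|.
\]
The two propositions of this section are proved by induction on $n$. The case $n=0$ is the zero operator on $\mathbb C$.

\subsection{Counting Quasimodes}

\begin{prop}\label{prop:Counting}
For all $\eta>0$ and $\rho\geq2$, there exists a subspace $\mathcal K_\rho\subset L^2(X)$ of dimension at most $C_\eta(\log\rho)^n$ such that, for all $\lambda\in\mathbb R$ and all $u\in\Dc$ supported in $B_\rho$,
\[
\dist(u,\mathcal K_\rho)\leq\eta\,Q_\rho(u,\lambda).
\]
\end{prop}

\begin{proof}
For $n=0$, take $\mathcal K_\rho=\mathbb C$. Let $n\geq1$ and $Q=Q_\rho(u,\lambda)$. Lemma~\ref{lem:Basic} with $w=1$ and $z=\lambda$ gives $\|\Gamma u\|\leq CQ$, and hence $\sum_Rd_R^2\leq CQ^2$.

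The function $v=J_*u$ satisfies $\|v\|+\|(-\Delta-\lambda)v\|\leq CQ$. The identity
\[
2\|\nabla v\|^2=\Re\scp{(-\Delta-\lambda)v}{(2x\cdot\nabla+\dim X)v}
\]
gives $\|\nabla v\|\leq CQ$. By Rellich's theorem, $v$ lies within $\eta Q$ of a finite-dimensional space which depends only on $\eta$.

Next, fix $R$ and $\nu$, and let $a=a_\nu$. We expand $u_{R\nu}=\sum_\xi e_\xi(x_a)u_\xi(x^a)$ in the orthonormal Fourier basis of the centred cube of side $8R$ in $X_a$. By \eqref{eq:Pieces}, the terms with $|\xi|>1/(\eta R)$ have total norm at most $C\eta d_R$. The number of the other frequencies is at most $C_\eta$. Each $u_\xi$ is supported in $B_{3R}$, and the Fourier coefficients of $(H_a-\lambda)u_{R\nu}$ are $(H^a-\lambda+|\xi|^2)u_\xi$. The induction hypothesis for $H^a$ gives a space $\mathcal K^a_{3R}$ such that
\[
\sum_\xi\dist(u_\xi,\mathcal K^a_{3R})^2\leq C\eta^2d_R^2.
\]
Thus, $u_{R\nu}$ lies within $C\eta d_R$ of a space of dimension at most $C_\eta(\log3R)^{n-1}$, which is independent of $u$ and $\lambda$. After multiplication by $1_{S_R}$, its elements are supported in $S_R$.

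Only scales $R\leq2\rho$ occur in \eqref{eq:Partition}. Let $\mathcal K_\rho$ be the sum of all the above spaces. Its dimension is at most $C_\eta(\log\rho)^n$. The shells $S_R$ have bounded overlap, so $\dist(u,\mathcal K_\rho)\leq C\eta Q$. It remains to replace $\eta$ by $\eta/C$.
\end{proof}

Let $\Lambda_\rho(K)$ be the set of $\lambda\in\mathbb R$ for which there exists $0\neq u\in\Dc$, supported in $B_\rho$, with $Q_\rho(u,\lambda)\leq K\|u\|$.

\begin{cor}\label{cor:Covering}
For $\rho\geq2$, the set $\Lambda_\rho(K)$ is covered by at most $C_K(\log\rho)^n$ intervals of length $\rho^{-2}$.
\end{cor}

\begin{proof}
Let $\lambda_1,\dots,\lambda_l\in\Lambda_\rho(K)$ have mutual distances greater than $4K\rho^{-2}$, and let $u_j$ be corresponding unit vectors. The spectral projections $P_j=1_{[-2K,2K]}(\rho^2(H-\lambda_j))$ are mutually orthogonal, and $\|(1-P_j)u_j\|\leq1/2$. Let $\Pi$ be the orthogonal projection onto $\mathcal K_\rho$, with $\eta=1/(4K)$. Then, $\|P_j\Pi u_j\|\geq1/4$. Therefore, $l/16\leq\sum_j\operatorname{tr}(\Pi P_j\Pi)\leq\dim\mathcal K_\rho$. A maximal family of such points gives the covering.
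\end{proof}

\subsection{Estimates away from the Quasimodes}

We consider two cases at once. In the first, $s=0$, $s'=1$, and $z$ is real. In the second, $s=s'\in(1/2,1)$ and $z$ is complex. In both cases, $s+s'<2$. We set
\[
U=\|\ang{x/\rho}^{-s}u\|,\qquad G^2=\rho^4\|\ang{x/\rho}^{s'}(H-z)u\|^2+\rho^3|\Im z|\,\|u\|\,\|\nabla u\|.
\]

\begin{prop}\label{prop:Apriori}
For every $\rho\geq2$, there exists a set $\mathcal F^s_\rho(H)$, covered by at most $C(\log\rho)^n$ intervals of length $\rho^{-2}$, such that $U\leq CG$ for all $u\in W^{2,2}$ whenever $\lambda=\Re z\notin\mathcal F^s_\rho(H)$.
\end{prop}

\begin{proof}
For $n=0$, take $[-\rho^{-2},\rho^{-2}]$. Let $n\geq1$. If $u\in W^{2,2}$, then $\|[\Delta,\chi_L]u\|_1\to0$ as $L\to\infty$. It therefore suffices to prove each of the following estimates for $u\in\Dc$. Let $\mathcal F'_\rho$ be the closed $\rho^{-2}$-neighbourhood of $\bigcup_{a\neq\amax}\mathcal F^0_\rho(H^a)$. It is covered by $C(\log\rho)^{n-1}$ intervals of length $\rho^{-2}$. Assume that $\lambda\notin\mathcal F'_\rho$.

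Let $R\geq\rho$ and $a=a_\nu$, and take the Fourier transform of $u_{R\nu}$ in $x_a$. If $|\xi|\leq1/\rho$, then $\lambda-|\xi|^2\notin\mathcal F^0_\rho(H^a)$, and the induction hypothesis applies in the variable $x^a$. The other frequencies are bounded by the gradient. Since $\|(H_a-\lambda)v\|\leq\|(H_a-z)v\|$, the estimate \eqref{eq:Pieces} gives
\begin{align}\label{eq:Poincare}
\|u_{R\nu}\|\leq C\rho R\,\|(H_a-\lambda)u_{R\nu}\|+\rho\|\nabla_au_{R\nu}\|\leq C\frac\rho R\,d_R.
\end{align}
We apply Lemma~\ref{lem:Basic} with $w=\ang{x/\rho}^{-1-s}$. Here, $\hat w\leq C\ang{x/\rho}^{s'-2}$, and $|x|^3w\hat w\leq C\rho^3$ in the second case. Hence, $\|w\,\Gamma u\|^2+\sum_Rw(R)^2d_R^2\leq C(\|\hat wu\|^2+G^2)$. We multiply \eqref{eq:Poincare} by $\ang{R/\rho}^{-s}$ and sum the squares. This bounds the part of $U$ outside $B_{3\rho}$, and the remaining part is at most $C\|\hat wu\|$. Thus,
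\[
U+\|w\,\Gamma u\|\leq C(\|\hat wu\|+G).
\]
For $L\geq1$ and $\tilde u=\chi_{L\rho}u$, we have $\|\hat wu\|\leq C\|\tilde u\|+CL^{s+s'-2}U$. We fix $L$ so large that the last term can be absorbed. Using \eqref{eq:Cutoff} to estimate $(H-z)\tilde u$, we arrive at
\begin{align}\label{eq:Reduction}
U\leq C(\|\tilde u\|+G),\qquad Q_{2L\rho}(\tilde u,\lambda)\leq C_1(\|\tilde u\|+G).
\end{align}
If also $\lambda\notin\Lambda_{2L\rho}(2C_1)$, the second inequality gives $\|\tilde u\|\leq G$. By Corollary~\ref{cor:Covering}, we can take $\mathcal F^s_\rho(H)=\mathcal F'_\rho\cup\Lambda_{2L\rho}(2C_1)$.
\end{proof}

\section{Scaling Limits}\label{sec:Scaling}

Throughout this section, the assumptions of Theorem~\ref{thm:Efimov} on the dimensions and the potentials are in force, and $\tau\in\mathbb R$ is fixed. Constants may now depend on $H$ and $\tau$.

Let $\mathcal D_\lambda$ be the space of $u\in W^{2,2}_{\mathrm{loc}}$ for which $\|u\|_{-1}$, $\|Zu\|_{-1}$, and $\|(H-\lambda)u\|_1$ are finite. For such $u$, \eqref{eq:Cutoff} gives $\|[\Delta,\chi_L]u\|_1\to0$. Hence, Lemma~\ref{lem:Basic} with $z=\lambda$ extends to $\mathcal D_\lambda$ whenever $\hat w(t)=O(1/t)$. Conversely, the lemma bounds $\|Zu_k\|_{-1}$ for a sequence as in \eqref{eq:N}. It follows that
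\[
\mathcal N_\tau=\{\phi\in\mathcal D_\tau\mid(H-\tau)\phi=0\}.
\]
For $\phi\in\mathcal N_\tau$ and $\rho\geq1$, we set $E_\rho(\phi)=\rho^{-1}\|\ang x\ang{x/\rho}^{-2}\phi\|$. Lemma~\ref{lem:Basic} with this weight and \eqref{eq:Cutoff} give
\begin{align}\label{eq:E}
\rho^2\|[\Delta,\chi_\rho]\phi\|+\rho^{-1}\|\chi_\rho\phi\|_1\leq CE_\rho(\phi).
\end{align}
If $\phi\in L^2$, then $E_\rho(\phi)\to0$ as $\rho\to\infty$.

\subsection{Consequences of a Fredholm Estimate}

We say that $H$ has property (F) if there exist $\delta_0>0$, $R_0\geq1$, and $C$ such that, for $|\lambda-\tau|\leq\delta_0$ and $u\in\mathcal D_\lambda$,
\begin{align}\tag{F}
\|u\|_{-1}\leq C\big(\|(H-\lambda)u\|_1+\|u\|_{L^2(B_{R_0})}\big).
\end{align}
In this case, $\mathcal N_\tau$ is finite-dimensional by elliptic regularity, and the restriction to $B_{R_0}$ is injective on it. We denote by $Pu$ the element of $\mathcal N_\tau$ which is closest to $u$ in $L^2(B_{R_0})$.

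\begin{lem}\label{lem:Structure}
Assume {\rm(F)}. The following holds for all sufficiently large $\rho$.
\begin{enumerate}[label=(\roman*)]
\item If $\rho^2|\lambda-\tau|\leq1$ and $u\in\mathcal D_\lambda$, then
\[
\|u-\chi_\rho Pu\|_{-1}\leq C\big(\|(H-\lambda)u\|_1+\rho^{-1}E_\rho(Pu)\big).
\]
\item Assume that $H$ has no resonance at $\tau$. If $u\in\Dc$ is supported in $B_L$, and $\rho=\min\{L,|\lambda-\tau|^{-1/2}\}$, then
\[
\|u-\chi_\rho Pu\|_{-1}\leq CL^{-1}Q_L(u,\lambda).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $\lambda$ close to $\tau$ and $Pu=0$, the last term in (F) can be omitted. Otherwise, there would exist $\lambda_k\to\tau$ and $u_k\in\mathcal D_{\lambda_k}$ with $Pu_k=0$, $\|u_k\|_{-1}=1$, and $\|(H-\lambda_k)u_k\|_1\to0$. The norms $\|Zu_k\|_{-1}$ are bounded by Lemma~\ref{lem:Basic}. Hence, a subsequence converges in $L^2_{\mathrm{loc}}$ to an element of $\mathcal N_\tau$ which is annihilated by $P$, that is, to zero. This contradicts (F).

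Let $\phi=Pu$, $E=E_\rho(\phi)$, and $F=(H-\lambda)u$. By \eqref{eq:E}, the function
\[
q=(H-\lambda)\chi_\rho\phi=(\tau-\lambda)\chi_\rho\phi-[\Delta,\chi_\rho]\phi
\]
satisfies $\|q\|_1\leq CE/\rho$. Since $P(u-\chi_\rho\phi)=0$ for $\rho\geq2R_0$, we obtain (i).

In (ii), we have $\|F\|_1\leq2L\|F\|$. If $\rho=L$, the claim follows from (i) and $E\leq C\|\phi\|\leq C\|u\|$. Otherwise, $\rho^2|\lambda-\tau|=1$. We apply (i) in the identity $\scp{\chi_\rho\phi}F=\scp q{\chi_\rho\phi}+\scp q{u-\chi_\rho\phi}$, and find that
\[
\|\chi_\rho\phi\|^2\leq CE^2+C\rho E\|F\|_1+\rho^2\|\chi_\rho\phi\|\,\|F\|.
\]
As $\rho\to\infty$, we have $E+\|(1-\chi_\rho)\phi\|=o(1)\|\phi\|$, uniformly on the finite-dimensional space $\mathcal N_\tau\subset L^2$. Thus, $E\leq\|\phi\|\leq C\rho L\|F\|$, and the claim again follows from (i).
\end{proof}

For the rest of this section, we make the following assumption, which will be established by induction:
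\begin{enumerate}
\item[(S)] Every $H^c$ with $\amin<c<\amax$ has property (F) and has no resonance at $\tau$.
\end{enumerate}

\subsection{Escaping Sequences}

For $\sigma\in\{-1/2,1\}$ and $\rho\geq1$, we use the weights
\[
w_{\sigma,\rho}(x)=(\ang x/\rho)^\sigma\ang{x/\rho}^{-\sigma-5/4},\qquad\omega_\sigma(y)=|y|^\sigma\ang y^{-\sigma-5/4}.
\]
They satisfy $\hat w_{\sigma,\rho}\leq2w_{\sigma,\rho}$ and $w_{1,\rho}\leq w_{-1/2,\rho}$. An \emph{escaping sequence} consists of $\rho_k\to\infty$, $\lambda_k\to\tau$, and $u_k\in\mathcal D_{\lambda_k}$ such that
\[
\sup_k\|w_{1,\rho_k}u_k\|<\infty,\qquad\big\||x|^2w_{1,\rho_k}(H-\lambda_k)u_k\big\|\to0.
\]
We rescale unitarily, $v_k(y)=\rho_k^{\dim X/2}u_k(\rho_ky)$. After passing to a subsequence, $|v_k|^2\diff y$ converges vaguely on $X\setminus\{0\}$ to a measure $m$ with $\int\omega_1^2\diff m<\infty$.

Let $h_k^a$ be the operator $\rho_k^2(H^a-\lambda_k)$, written in the variable $y^a$. Let $J$ be a tube cut-off at $X_a'$, in the variable $y$. Then, $\rho_k^2I_a(\rho_ky)\to0$ uniformly on $\supp J$. Together with Lemma~\ref{lem:Basic}, this gives
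\begin{align}\label{eq:Local}
\|J(h_k^a-\Delta_a)v_k\|\to0,\qquad\sup_k\big(\|\nabla_a(Jv_k)\|+\|[\Delta,J]v_k\|\big)<\infty.
\end{align}
The lemma also gives a constant $C$ such that, for every compact $K\subset X\setminus\{0\}$,
\begin{align}\label{eq:Zbound}
\limsup_k\|\omega_1Zv_k\|_{L^2(K)}\leq C.
\end{align}

\begin{lem}\label{lem:Channel}
Let $J$ be a tube cut-off at $X_c'$, and let $\Pi_k$ be the orthogonal projection onto the rescaled space $L^2(X_c)\otimes\ker(H^c-\tau)$.
\begin{enumerate}[label=(\roman*)]
\item For all $\delta>0$, we have $\int_{0<|y^c|<\delta}|J|^2\diff m\leq C\delta^2$.
\item If the measure $|J|^2m$ is carried by $X_c$, then $\|(1-\Pi_k)Jv_k\|\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:Local}, the sequence $(h_k^c-\Delta_c)Jv_k$ is bounded. If $c=\amin$, only (ii) with $\tau\neq0$ needs a proof. It follows because pairing this sequence with $Jv_k$ gives $\rho_k^2|\lambda_k|\,\|Jv_k\|^2\leq C$.

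Let $c\neq\amin$, and take the Fourier transform of $Jv_k$ in $y_c$. By \eqref{eq:Local}, the frequencies $|\xi|>\rho_k^{1/2}$ contribute $o(1)$. For the others, the energies $\lambda_k-|\xi|^2/\rho_k^2$ converge to $\tau$ uniformly. We apply Lemma~\ref{lem:Structure}(ii) to $H^c$ at these energies, with $L=\rho_k$. The radius $\rho$ in that lemma tends to infinity uniformly, so removing $\chi_\rho$ causes an error $o(1)$ in $L^2$. Integrating over $\xi$, we obtain
\[
Jv_k=p_k+q_k+o(1),\qquad p_k=\Pi_kp_k,\qquad\|p_k\|+\big\|(|y^c|+\rho_k^{-1})^{-1}q_k\big\|\leq C.
\]
The space $\ker(H^c-\tau)$ is finite-dimensional. Hence, $p_k\to0$ in $L^2(\{|y^c|\geq\delta\})$ for every $\delta>0$. Moreover, $\limsup_k\|q_k\|_{L^2(\{|y^c|\leq\delta\})}\leq C\delta$. This proves (i). Under the assumption of (ii), $q_k\to0$ on every set $\{|y^c|\geq\delta\}$, and therefore $q_k\to0$.
\end{proof}

\begin{prop}\label{prop:Vanishing}
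The measure $m$ is carried by the three-dimensional spaces $X_a$. Moreover, $m=0$ in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item The norms $\|w_{-1/2,\rho_k}u_k\|$ are bounded.
\item No $H^a$ with $\dim X_a=3$ has the eigenvalue $\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $a\neq\amax$, and assume that $m(X_b')=0$ for all $b<a$. Assume also that
\begin{align}\label{eq:Sigma}
\int\omega_\sigma^2\diff m<\infty\quad\text{for some }\sigma\in\{-1/2,1\}\text{ with }2\sigma\leq\dim X_a-4.
\end{align}
We show that $m(X_a')=0$. By induction on $a$, this gives the first assertion, with $\sigma=1$, and case~(i), with $\sigma=-1/2$. Case~(ii) follows from the first assertion and Lemma~\ref{lem:Channel}(ii).

\smallskip\noindent\emph{Step 1: The density matrix.}
For $f,g\in C_0^\infty(X_a')$, choose a tube cut-off $J=\theta\zeta_a$ with $\theta=1$ near their supports. We define
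\[
T_kf=\zeta_a\int_{X_a}f(y_a)v_k(y_a,\cdot)\diff y_a\in L^2(X^a),\qquad\gamma(f,g)=\lim_k\scp{T_kf}{T_kg}.
\]
On the tube, $m$ is carried by $X_a$. Hence, the limit does not depend on the width of the tube. By a diagonal argument, it exists along a subsequence for all $f,g$.

It suffices to prove that $\gamma=0$. Indeed, let $J=\theta\zeta_a$ be any tube cut-off, and expand $Jv_k$ in a Fourier basis $e_\xi$ of a cube in $X_a$. By \eqref{eq:Local}, we have $\|Jv_k\|^2\leq\sum_{|\xi|\leq L}\|T_k(\theta\overline{e_\xi})\|^2+CL^{-2}$. If $\gamma=0$, then $Jv_k\to0$.

Let $\{f_l\}\subset C_0^\infty(X_a')$ be an orthonormal basis of $L^2(X_a)$. For every smooth function $\beta$ on $X_a'$, Bessel's inequality gives $\sum_l\gamma(\beta f_l,\beta f_l)\leq\int_{X_a'}|\beta|^2\diff m$. In particular, $\gamma(\omega_\sigma\,\cdot,\omega_\sigma\,\cdot)$ is the form of a non-negative trace-class operator. Diagonalising it, and writing $(\psi,f)=\int_{X_a}\psi f$, we find functions $\psi_i$ such that
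\begin{align}\label{eq:Gamma}
\gamma(f,g)=\sum_i\overline{(\psi_i,f)}\,(\psi_i,g),\qquad\sum_i|\psi_i|^2\diff y_a\leq m\quad\text{on }X_a'.
\end{align}
This formula extends $\gamma$ to all functions with $f/\omega_\sigma\in L^2(X_a)$, including the Schwartz functions.

On the tube, $Z$ is a vector field in $y_a$ which does not depend on $y^a$. We apply Bessel's inequality to $Zv_k$ in the same way, integrate by parts, and use \eqref{eq:Zbound}. This gives
\begin{align}\label{eq:Zpsi}
\sum_i\big(\|\omega_1\psi_i\|^2+\|\omega_1Z\psi_i\|^2\big)<\infty,
\end{align}
where $Z\psi_i$ is the distributional derivative on $X_a'$. It is also the distributional derivative on $X_a\setminus\{0\}$. Indeed, on a compact subset of this set, $Z$ annihilates the cut-offs $1-\zeta(|y^c|/\delta)$, for $c>a$ and small $\delta$.

\smallskip\noindent\emph{Step 2: Stationarity.}
By \eqref{eq:Local},
\[
h_k^aT_kf=T_k\Delta f-\int_{X_a}f\,[\Delta,J]v_k\diff y_a+o(1).
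\]
The integral is bounded in $L^2(X^a)$, and is supported in $\supp\nabla\zeta_a$. On this set, $T_kg\to0$ in $L^2$. Since $h_k^a$ is symmetric, we conclude that
\begin{align}\label{eq:Stationary}
\gamma(\Delta f,g)=\gamma(f,\Delta g).
\end{align}

\smallskip\noindent\emph{Step 3: Removing the singularities.}
We extend \eqref{eq:Stationary} to $C_0^\infty(X_a)$. To this end, we admit the sets $X_c'$, for $c>a$, into the supports one at a time, in order of decreasing dimension. Let $f$ be admitted at the step for $c$, and set $f_\delta=\zeta(|y^c|/\delta)f$. Then, $f-f_\delta$ was admitted before. By the Cauchy--Schwarz inequality, it suffices to show that $\gamma(h,h)\to0$ as $\delta\to0$, for $h=f_\delta$ and $h=\Delta f_\delta$.

Let $c\neq\amax$ and $j=\dim X_a-\dim X_c$. By \eqref{eq:Gamma},
\[
\gamma(h,h)\leq\|h\|^2\,m(X_a'\cap\supp f_\delta)\leq C\delta^{j-4}\,m(X_a'\cap\supp f_\delta).
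\]
This tends to zero if $j\geq6$. If $j=3$, the last factor is $O(\delta^2)$ by Lemma~\ref{lem:Channel}(i), because $\supp f$ meets $X_c$ only in $X_c'$. For $c=\amax$, we use \eqref{eq:Sigma}:
\[
\gamma(h,h)\leq C\delta^{\dim X_a-4-2\sigma}\int_{0<|y|\leq2\delta}\omega_\sigma^2\diff m\to0.
\]
By density, \eqref{eq:Stationary} now holds for all Schwartz functions. Thus, $\gamma(f_t,f_t)$ is independent of $t$, where $f_t=\e^{\I t\Delta}f$.

\smallskip\noindent\emph{Step 4: Vanishing.}
Let $\hat f\in C_0^\infty(X_a\setminus\{0\})$. Plancherel's theorem in $t$ gives
\begin{align}\label{eq:Smoothing}
\int_{\mathbb R}|(\psi,f_t)|^2\diff t\leq C_f\|\psi\|^2,
\end{align}
and the same holds for the components of $yf$. By non-stationary phase, there exists $\theta\in C_0^\infty(X_a\setminus\{0\})$ such that, with $\theta_T=\theta(\cdot/T)$, we have $\|(1-\theta_T)f_t/\omega_\sigma\|\to0$ as $T\to\infty$, uniformly in $t\in[T,2T]$.

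The vector field $Y=\nabla r/r$ on $X_a\setminus\{0\}$ satisfies $Y\cdot y=1$ and $Y\cdot\nabla=r^{-2}Z$. From $yf_t=(yf)_t-2\I t\nabla f_t$, we get
\[
(\theta_T\psi_i,f_t)=(Y\theta_T\psi_i,(yf)_t)+2\I t\,(\dv(Y\theta_T\psi_i),f_t).
\]
On $\supp\theta_T$, the weight $\omega_1$ is comparable to $T^{-5/4}$. Hence, \eqref{eq:Zpsi} and \eqref{eq:Smoothing} give
\[
\frac1T\int_T^{2T}\gamma(\theta_Tf_t,\theta_Tf_t)\diff t\leq CT^{-1}T^{-2}T^{5/2}\to0.
\]
Therefore, $\gamma(f,f)=0$. The Fourier transform of each $\psi_i$ is thus supported at the origin, and $\psi_i$ is a polynomial. Since $\omega_1\psi_i\in L^2(X_a)$ and $\dim X_a\geq3$, it is zero.
\end{proof}

\subsection{The Fredholm Estimate}

\begin{cor}\label{cor:Fredholm}
Assume {\rm(S)}, and let $s\in\{-1,-3/4\}$. There exist $\delta_0>0$, $R_0$, and $C$ such that, for $|\lambda-\tau|\leq\delta_0$ and $u\in\mathcal D_\lambda$,
\begin{align}\label{eq:Fredholm}
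\|u\|_s\leq C\big(\|(H-\lambda)u\|_{s+2}+\|u\|_{L^2(B_{R_0})}\big).
\end{align}
In particular, $H$ has property {\rm(F)}. If no $H^a$ with $\dim X_a=3$ has the eigenvalue $\tau$, then \eqref{eq:Fredholm} also holds for $s=0$, and $H$ has no resonance at $\tau$.
\end{cor}

\begin{proof}
Let $\sigma=-1/2$ if $s<0$, and $\sigma=1$ if $s=0$. For every $\eta>0$, there exist $\delta_0$, $R_1\geq1$, and $C_\eta$ such that, for $\rho\geq R_1$, $|\lambda-\tau|\leq\delta_0$, and $u\in\mathcal D_\lambda$,
\begin{align}\label{eq:Shell}
\|u\|_{L^2(\{\rho\leq|x|\leq2\rho\})}\leq\eta\|w_{\sigma,\rho}u\|+C_\eta\big\||x|^2w_{\sigma,\rho}(H-\lambda)u\big\|.
\end{align}
Otherwise, normalised counterexamples would form an escaping sequence with $\|w_{\sigma,\rho_k}u_k\|\leq1/\eta$ and $m(\{1\leq|y|\leq2\})\geq1$, in contradiction to Proposition~\ref{prop:Vanishing}.

Let $W=\ang x^s\ang{x/L}^{-1-s}$ with $L\geq1$, so that $\|Wu\|<\infty$. Because $-5/4<-1\leq s<\sigma$, summing geometric series gives $\sum_{\rho=1,2,4,\dots}W(\rho)^2w_{\sigma,\rho}^2\leq CW^2$, uniformly in $L$. We multiply \eqref{eq:Shell} by $W(\rho)$ and sum the squares over dyadic $\rho\geq R_1$. For small $\eta$, the first term on the right can be absorbed. The limit $L\to\infty$ gives \eqref{eq:Fredholm} with $R_0=2R_1$.
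\end{proof}

\section{Proofs of Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:LAP}]
Let $\rho=\varepsilon^{-1/2}$. We choose $\mathcal E_\varepsilon$ to cover $\mathcal F^s_\rho(H)$ and all the sets $\mathcal F^0_\rho(H^a)$, including $a=\amax$. Proposition~\ref{prop:Apriori} with $s=0$ shows that $\mathcal F^0_\rho(H^a)$ contains the eigenvalues of $H^a$. This proves (a).

For (b), let $u=(H-z)^{-1}F$ with $\|\ang{x/\rho}^sF\|=1$, so that $|\scp uF|\leq U$. The imaginary and real parts of $\scp uF$ give $|\Im z|\,\|u\|^2\leq U$ and $\|\nabla u\|^2\leq U+C\ang z\|u\|^2$. Consequently, $|\Im z|\,\|u\|\,\|\nabla u\|\leq C\ang z^{1/2}U$. Proposition~\ref{prop:Apriori} yields
\[
U^2\leq C\rho^4+C\ang z^{1/2}\rho^3U,
\]
which implies \eqref{eq:LAP}.

For (c), let $u_1,\dots,u_l$ be orthonormal eigenfunctions with eigenvalues outside $\mathcal F'_\rho$. They satisfy \eqref{eq:Reduction} with $s=0$ and $G=0$. Let $\Pi$ be the orthogonal projection onto the space $\mathcal K_{2L\rho}$ of Proposition~\ref{prop:Counting}, with $\eta=1/(2C_1)$. Then, $1\leq C\|\chi_{L\rho}u_j\|\leq2C\|\Pi\chi_{L\rho}u_j\|$. The squared Hilbert--Schmidt norm of $\Pi\chi_{L\rho}$ is at most $\dim\mathcal K_{2L\rho}$. Hence, $l\leq C(\log\rho)^n$.
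\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Efimov}]
By Corollary~\ref{cor:Fredholm} and induction over the subsystems, (S) holds for every system none of whose proper subsystems has a resonance at $\tau$.

Suppose first that some proper subsystem $H^c$ has a resonance at $\tau$, and choose $c$ minimal. Then, $H^c$ satisfies (S), and the last assertion of Corollary~\ref{cor:Fredholm} provides the required index $a<c$. It remains to show that eigenvalues cannot accumulate at $\tau$ if $H$ satisfies (S).

Assume that (S) holds and that $u_k$ are eigenfunctions with eigenvalues $\tau\neq\lambda_k\to\tau$. We may assume that $\lambda_k-\tau=\pm\rho_k^{-2}$ with a fixed sign. Let $\phi_k=Pu_k$. By Lemma~\ref{lem:Structure}(i), $\phi_k\neq0$ for large $k$. Let $v_k$ and $v_k'$ be the rescalings of $\phi_k$ and $u_k$ by $\rho_k$. We normalise $u_k$ so that
\begin{align}\label{eq:Normalisation}
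\|\ang y^{-1}v_k\|=1.
\end{align}
Then, $E_{\rho_k}(\phi_k)\leq1$. Lemmas~\ref{lem:Structure}(i) and~\ref{lem:Basic} give
\begin{align}\label{eq:Difference}
\big\|(|y|+\rho_k^{-1})^{-1}(v_k'-v_k)\big\|+\|\ang y^{-1}Zv_k\|+\|\ang y^{-1}Zv_k'\|\leq C.
\end{align}
Thus, $\phi_k$ and $u_k$ are escaping sequences, at the energies $\tau$ and $\lambda_k$, respectively.

We identify their limits. A channel $\alpha$ consists of an index $a$ with $\dim X_a=3$ and a member $e_\alpha$ of a fixed orthonormal basis of $\ker(H^a-\tau)$. Let $e_{\alpha,k}$ be the rescaling of $e_\alpha$. By \eqref{eq:Local}, the functions $\int\zeta_a\overline{e_{\alpha,k}}\,v_k\diff y^a$ converge along a subsequence in $L^2_{\mathrm{loc}}(X_a\setminus\{0\})$. The limit $f_\alpha$ is independent of the width of the tube. We define $f_\alpha'$ from $v_k'$ in the same way. By Proposition~\ref{prop:Vanishing} and Lemma~\ref{lem:Channel}(ii), for $h\in C_0^\infty(X\setminus\{0\})$,
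\begin{align}\label{eq:Profiles}
\int_Xh\,\overline{v_k}\,v_k'\to\sum_\alpha\int_{X_a}h\,\overline{f_\alpha}f_\alpha',
\end{align}
and likewise for $|v_k|^2$ and $|v_k'|^2$.

Since $e_\alpha\in L^2$, the estimate \eqref{eq:E} for $H^a$ gives $\|[\Delta,\zeta_a]e_{\alpha,k}\|\to0$. Hence, \eqref{eq:Local} implies that $\Delta f_\alpha=0$ and $-\Delta f_\alpha'=\pm f_\alpha'$ on $X_a\setminus\{0\}$. By \eqref{eq:Normalisation} and \eqref{eq:Difference}, the functions
\[
\ang y^{-1}f_\alpha,\qquad|y|^{-1}(f_\alpha'-f_\alpha),\qquad\ang y^{-1}y\cdot\nabla f_\alpha'
\]
are square-integrable. We expand in spherical harmonics. The first condition gives $f_\alpha=c_\alpha/|y|$. For the lower sign, the second condition gives $f_\alpha'=c_\alpha\e^{-|y|}/|y|$. For the upper sign, the third condition gives $f_\alpha'=0$, and then the second gives $c_\alpha=0$. In both cases,
\[
\overline{f_\alpha}f_\alpha'=|c_\alpha|^2\,\e^{-|y|}|y|^{-2}\geq0.
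\]

On the other hand, $v_k$ and $v_k'$ are almost orthogonal because their energies differ. Green's formula, \eqref{eq:Cutoff}, and \eqref{eq:Difference} give, for $L\geq1$,
\[
|\scp{\chi_Lv_k}{v_k'}|=|\scp{[\Delta,\chi_L]v_k}{v_k'}|\leq CL^{-1}\|v_k'\|_{L^2(\{L\leq r\leq2L\})}.
\]
The upper limit as $k\to\infty$ is at most $C/L$, because $f_\alpha'\in L^2$. For small $\delta$, we split $\chi_L=\chi_\delta+(\chi_L-\chi_\delta)$. We use \eqref{eq:Difference} for the first part and \eqref{eq:Profiles} for the second, and obtain
\[
\limsup_k\int\chi_\delta|v_k|^2+\sum_\alpha|c_\alpha|^2\int_{X_a}(\chi_L-\chi_\delta)\frac{\e^{-|y|}}{|y|^2}\leq C(\delta+L^{-1}).
\]
Letting $L\to\infty$ and $\delta\to0$, we see that all $c_\alpha$ vanish and that $v_k\to0$ in $L^2_{\mathrm{loc}}(X)$.

Finally, we apply \eqref{eq:Fredholm} with $s=-3/4$ to $(1-\chi_{\rho_k})\phi_k$. By \eqref{eq:E}, this gives $\|\ang y^{-3/4}v_k\|\leq C$. Therefore, $\|\ang y^{-1}v_k\|\to0$, which contradicts \eqref{eq:Normalisation}.
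\end{proof}

\appendix

\section{Optimality of the Covering Bound}\label{appx}

\begin{prop}
Let $d,n\geq1$. There exists an operator of the form \eqref{eq:H} on $X=(\mathbb R^d)^n$, with chain length $n$, whose eigenvalues cannot be covered by $o(|\log\varepsilon|^n)$ intervals of length $\varepsilon$. Moreover, for $0<\mu<2$, there exists a potential $v=O(\ang x^{-\mu})$ on $\mathbb R^d$ such that the covering numbers of the eigenvalues of $-\Delta+v$ are not bounded by any power of $|\log\varepsilon|$.
\end{prop}

\begin{proof}
Let $f\in C_0^\infty(\{1<|x|<2\})$ be a unit vector in $L^2(\mathbb R^d)$, and let $c=100\|\Delta f\|$. Set $v=-c\,4^{-j}$ on $\{2^j\leq|x|<2^{j+1}\}$, for $j\geq0$, and $v=0$ elsewhere. The negative spectrum of $-\Delta+v$ is discrete. Testing with $f(2^{-j}\,\cdot)$, we find an eigenvalue $\lambda_j$ with $|\lambda_j+c\,4^{-j}|\leq c\,4^{-j}/100$. For each subset of $\{0,\dots,k\}$ with $n$ elements, the sum of the corresponding $\lambda_j$ is an eigenvalue of $H=\sum_{i=1}^n(-\Delta_i+v(x_i))$. Two different subsets give sums which differ by more than $c\,4^{-k}/2$. Thus, at least $\binom{k+1}n$ intervals of this length are needed.

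For the second assertion, choose $\beta<1$ with $3\beta>1+\mu$. For each large dyadic $R$, take $\lfloor R^{1-\beta}\rfloor$ disjoint shells of width $R^\beta$ in $\{R\leq|x|<2R\}$, and set $v=-R^{-\mu}(1+iR^{\beta-1})$ on the $i$-th shell. Set $v=0$ elsewhere. Each of these values lies within $CR^{-2\beta}$ of an eigenvalue. This gives $\lfloor R^{1-\beta}\rfloor$ eigenvalues with mutual distances greater than $R^{\beta-1-\mu}/2$.
\end{proof}

\end{document}
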